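\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\HL}{\mathrm{HL}}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\Ssc}{\Sigma_{\mathrm{sc}}}
\newcommand{\Spl}{\Sigma_{\mathrm{pl}}}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\res}{res}

\begin{document}

\begin{center}
{\LARGE\bf The components of the Hodge locus\\[4pt] up to the codimension of the cubic scroll}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
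\end{center}

\begin{abstract}
Consider smooth hypersurfaces of degree $d\ge3$ and even dimension $n$, with $d\ge7$ or $n\ge10$. We prove that the largest component of their Hodge locus which does not come from a reducible section by a $\P^{\frac n2+1}$ is the locus of hypersurfaces containing a cubic scroll. For quartics the scroll is replaced by a complete intersection of type $(1,\dots,1,2,2)$. This determines the three largest components for $d\ge4$, the two largest for cubics, and the $\lfloor d/2\rfloor+1$ largest when $n\ge2d-4$. The components need not contain the Fermat variety or be reduced. The proof uses the recently established Eisenbud--Green--Harris conjecture.
\end{abstract}

\section{Introduction}

Let $T$ be the space of forms of degree $d\ge3$ defining smooth hypersurfaces $X\subseteq\P^{n+1}$ of dimension $n=2k\ge2$. A rational Hodge cycle in $H^n(X)$ is \emph{non-trivial} if its primitive part is not zero. The hypersurfaces carrying such a cycle form the \emph{Hodge locus} $\HL_{n,d}\subseteq T$. Except for cubic surfaces, it is a countable union of proper algebraic subvarieties \cite{CDK}. By a \emph{component} we mean a maximal irreducible subvariety of $\HL_{n,d}$. The problem is to list the components in order of increasing codimension.

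For surfaces, Green \cite{Gre} and Voisin \cite{Voi88} showed that the list starts with the surfaces containing a line, and Voisin \cite{Voi89} showed that it continues with those containing a conic. In higher dimension Otwinowska \cite{Otw02} proved that the hypersurfaces containing a $\P^k$ come first when $d\gg n$. In the same asymptotic range she showed that all components of small codimension come from cycles of small degree \cite{Otw03,Otw04}. For arbitrary degree, attention has focused on components through the Fermat variety. Movasati \cite{Mov17} found the sharp lower bound for their codimension. Villaflor \cite[Theorem 1.1]{Vil} proved that only the linear component attains it when $d\neq3,4,6$, and he bounded the next codimension by that of the quadric component. Duque Franco and Villaflor \cite{DV} characterized the first component through Fermat in the remaining degrees.

We continue the list beyond the linear and quadric components, with no reference to the Fermat variety and without assuming $d\gg n$. Consider the forms $F\in T$ of the following shapes:
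\begin{align}
F&=fg+\sum_{i=1}^{k}\ell_iQ_i, &&\deg f=e,\quad 1\le e\le d/2,\label{m1}\\
F&=q_1g_1+q_2g_2+\sum_{i=1}^{k-1}\ell_iQ_i, &&\deg q_1=\deg q_2=2,\quad d\ge4,\label{m2}\\
F&=\det\begin{pmatrix}u_1&u_2&u_3\\ v_1&v_2&v_3\\ g_1&g_2&g_3\end{pmatrix}+\sum_{i=1}^{k-1}\ell_iQ_i,&&\deg u_i=\deg v_i=1,\label{m3}
\end{align}
where the $\ell_i$ are linear. Denote the closures of these families by $\Sigma_e$, $\Sigma_{2,2}$ and $\Ssc$. The union $\Spl:=\bigcup_e\Sigma_e$ consists of the $F$ which factor on some $\P^{k+1}$. A general member of $\Ssc$ contains the \emph{cubic scroll} cut out by the $\ell_i$ and the $u_iv_j-u_jv_i$; for $n=2$ this is a twisted cubic. Put $\Sigma_*:=\Ssc$ if $d\ne4$, and $\Sigma_*:=\Sigma_{2,2}$ if $d=4$.

\begin{thm}\label{main}
Let $n=2k\ge2$ and $d\ge3$, and assume that $d\ge7$ or $n\ge10$. Then $\Sigma_*$ is a component of $\HL_{n,d}$ of codimension
\[
\kappa_*=\begin{cases}
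\binom{k+d}{d}+2\binom{k+d-1}{d-1}-(k^2+8k+3)&\text{if }d\ge5,\\[2pt]
2\binom{k+4}{4}-\binom{k+2}{4}-(k^2+6k+2)&\text{if }d=4,\\[2pt]
\binom{k+1}{3}+2\binom{k-1}{2}&\text{if }d=3.
\end{cases}
\]
Every component of $\HL_{n,d}$ other than $\Sigma_1,\dots,\Sigma_{\lfloor d/2\rfloor}$ and $\Sigma_*$ has codimension strictly greater than $\kappa_*$.
\end{thm}

\begin{cor}\label{order}
Under the same hypotheses, the list of components of $\HL_{n,d}$ begins as follows. In each row the codimensions increase strictly, and every component not listed has greater codimension.
\[
\begin{array}{l|l}
d=3&\Sigma_1,\ \Ssc\\
d=4&\Sigma_1,\ \Sigma_2,\ \Sigma_{2,2}\\
d=5&\Sigma_1,\ \Sigma_2,\ \Ssc\\
d\ge6&\Sigma_1,\ \Sigma_2,\ \Sigma_3\\
d\ge6\text{ and }n\ge2d-4&\Sigma_1,\ \Sigma_2,\ \dots,\ \Sigma_{\lfloor d/2\rfloor},\ \Ssc
\end{array}
\]
\end{cor}

For surfaces of degree $d\ge7$, Theorem \ref{main} extends Voisin's classification from codimension $2d-7$ to codimension $3d-11$. For cubics, Movasati \cite[\S5]{Mov19} studied the family $\Ssc$ in correspondence with Deligne, and suggested from computer calculations that it has the second smallest codimension. The first row confirms this. Our proof also covers cubics of dimension $6$ and $8$; see \S\ref{final}, where we list the eight pairs $(n,d)$ left open.

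At the Fermat point the Jacobian ideal is monomial, and \cite{Mov17,Vil} bound tangent spaces by counting divisors of monomials. The Eisenbud--Green--Harris conjecture, proved in characteristic zero in the preprint \cite{OAI}, makes such counts available at every point; we use it as stated in Theorem \ref{egh}. Its connection with Hodge loci goes back to Otwinowska. The counts alone stop short of $\kappa_*$, and we supplement them in two ways.

First we differentiate the periods along the Hodge locus, as in \cite{Voi89,Otw03}. This shows that the low degree equations attached to a Hodge cycle cut out a set supporting it, unless they produce new conditions on the tangent space of the reduced locus. Second, we take a smallest linear space supporting a cycle and cut it until the section of $X$ becomes smooth. This reduces the theorem to cycles whose support spans the ambient space. For those, the classical bound for the Hilbert function of a non-degenerate variety improves the monomial count enough.

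In \S\ref{periods} we study periods and supports. The monomial estimates are in \S\ref{monomials}. In \S\ref{reduction} we reduce Theorem \ref{main} to a weighted inequality, Theorem \ref{weighted}, which is proved in \S\ref{proof} and \S\ref{small}. The remaining cases are discussed in \S\ref{final}.

\section{Periods and support of a Hodge cycle}\label{periods}

We write
\[
s=k+1,\quad m=d-2,\quad\sigma=sm,\quad S=\C[x_1,\dots,x_{2s}],\quad [i]=1+t+\dots+t^{i-1},
\]
and assume $\sigma\ge d$, which excludes only cubic surfaces. Sequences are identified with their generating series, are compared term by term, and vanish at negative indices. The Jacobian ideal of $F$ is $J$, the hyperplane class is $\theta$, and $Z(W)$ is the projective zero set of $W\subseteq S$.

A \emph{functional of degree $D$} is an element $\psi\in S_D^*$. For $u\in S_j$, the functional $u\psi$ of degree $D-j$ is $P\mapsto\psi(uP)$. If $\psi\ne0$, then $h_\psi(j):=\dim S_j\psi$ is the Hilbert function of the Artinian Gorenstein algebra $S/\Ann\psi$, and $h_\psi(j)=h_\psi(D-j)$.

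For $\lambda\in H^n(X,\Q)$ and $i\ge-1$ define a functional of degree $\sigma+id$ by
\[
\phi_i(P)=(k+i)!\int_X\res\Big(\frac{P\,\Omega}{F^{k+1+i}}\Big)\wedge\lambda ,
\]
where $\Omega$ is the standard generator of $\Omega^{n+1}_{\P^{n+1}}(n+2)$. Extend $\lambda$ flatly, and let $D_U$ be the derivative in the direction $U\in S_d$. Differentiation and Griffiths' reduction of the pole order give
\begin{equation}\label{rules}
D_U\phi_i=-U\phi_{i+1},\qquad \phi_{i+1}(P\,\partial_aF)=\phi_i(\partial_aP).
\end{equation}
By \cite{Gri}, $\lambda$ is Hodge if and only if $\phi_{-1}=0$, and it is then non-trivial if and only if $\phi_0\neq0$. In that case we put $I=\Ann\phi_0$ and $h=h_{\phi_0}$. This is the ideal $J^{F,\lambda}$ of \cite{Vil}, and $I_d$ is the Zariski tangent space of the local Hodge locus of $\lambda$.

\begin{dfn}
A \emph{Hodge family} $(V,\lambda)$ is a connected, simply connected, locally closed complex submanifold $V\subseteq T$ with a flat rational class $\lambda$ which is a non-trivial Hodge cycle at each point. For $F\in V$ and $0\le j\le d$ put
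\[
K_j=\{u\in S_j: uS_{d-j}\subseteq T_FV\},\qquad H(j)=\dim S_j/K_j .
\]
Let $M_D$ be the space of functionals of degree $D$ killed by $J$ and by $K_d=T_FV$.
\end{dfn}

We freely shrink $V$ so that the spaces under consideration form vector bundles, and we work at a very general point $F$. Every Hodge cycle at $F$ then remains Hodge along $V$.

We have $H(d)=\codim V$, and $\phi_0\in M_\sigma$ by \eqref{rules}. If $M_D=0$, then $M_{D'}=0$ for all $D'\ge D$. For $D\ge d$, all the $K_j$ kill $M_D$, so $H\ge h_\psi$ for $\psi\in M_D$, in degrees at most $d$. If moreover a linear form $\ell$ kills $\psi$, the inclusions $K_j\subseteq K_j+\ell S_{j-1}\subseteq\Ann\psi$ give
\begin{equation}\label{add}
H(j)\ \ge\ h_\psi(j)+\dim S_{j-1}/(K_j:\ell)\ \ge\ h_\psi(j)+h_{\ell\phi_0}(j-1).
\end{equation}

\begin{dfn}
Let $W$ be a holomorphic subbundle of $V\times S_e$. It is \emph{unobstructed} if $W^{i+1}\phi_i=0$ on $V$ for all $i\ge0$. Otherwise it is \emph{obstructed at order $i$}, where $i$ is the first index for which this fails.
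\end{dfn}

\begin{prop}\label{obs}
Let $i\ge1$ and let $g\colon V\to S_e$ be holomorphic, with $g^i\phi_{i-1}=0$ on $V$. Then
\[
K_d\,g^i\phi_i\subseteq S_e\,g^{i-1}\phi_{i-1}\qquad\text{and}\qquad g^{i+1}\phi_i\in M_{\sigma-e+i(d-e)}.
\]
In particular, if $e<d$ and $M_{\sigma+d-2e}=0$, then $I_e$ is unobstructed.
\end{prop}

\begin{proof}
Differentiating along $U\in K_d$ gives $Ug^i\phi_i=i(D_Ug)g^{i-1}\phi_{i-1}$. This is the inclusion, and multiplying by $g$ shows that $K_d$ kills $g^{i+1}\phi_i$. Also $\phi_i(g^{i+1}P\partial_aF)=\phi_{i-1}(\partial_a(g^{i+1}P))=0$. Finally, if a bundle is obstructed at order $i$, then by polarization it has a local section $g$ with $g^{i+1}\phi_i\ne0$; and for $I_e$ we must have $i\ge1$.
\end{proof}

We say that $\lambda$ is \emph{supported on} a closed set $Z\subseteq\P^{n+1}$ if, modulo $\Q\theta^k$, it comes from $H_n(X\cap Z,\Q)$. By \cite[8.2.7]{Del} and semisimplicity, a Hodge cycle supported on $Z$ comes, modulo $\theta^k$, from Hodge classes on resolutions of the components of $X\cap Z$. We will use three consequences.
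\begin{itemize}
\item If a non-trivial Hodge cycle is supported on $Z$, then some irreducible component of $Z$, of dimension at least $k$, supports a non-trivial Hodge cycle.
\item If a non-trivial Hodge cycle is supported on a $\P^{k+1}$, then $F\in\Spl$.
\item A Hodge cycle supported on a hyperplane $Z(\ell)$ stays Hodge along $F+\ell S_{d-1}$, so $\ell$ kills its functional $\phi_0$.
\end{itemize}

The monodromy argument in the next proof is in the spirit of \cite{Otw04,OS}.

\begin{prop}\label{supp}
If $1\le e\le d-2$ and $W\subseteq S_e$ is unobstructed, then $\lambda$ is supported on $Z(W)$.
\end{prop}

\begin{proof}
We may assume $W\ne0$. Consider the linear system $\mathcal L=\C F+WS_{d-e}$, with base locus $B=X\cap Z(W)$. For small $U\in WS_{d-e}$, Taylor's formula and \eqref{rules} show that the value of $\phi_{-1}$ at $F+U$ is $\sum_{i\ge0}(-U)^i\phi_{i-1}/i!=0$. By analytic continuation, all parallel transports of $\lambda$ within $\mathcal L\cap T$ are Hodge.

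The local system $H^n(X_t,\C)$ on $\mathcal L\cap T$ is semisimple \cite[4.2.6]{Del}. We claim that it has at most one non-constant simple factor. The system $\mathcal L$ embeds $\P^{n+1}\setminus Z(W)$ in a projective space; let $Y$ be the closure of the image. For general $t$, the variety $X_t\setminus B$ is a smooth dense open subset of a hyperplane section $Y_t$. In the exact sequence
\[
H^n_c(X_t\setminus B)\longrightarrow H^n(X_t)\longrightarrow H^n(B)
\]
the last term is constant, and the first map factors through the weight $n$ quotient of $H_c^n(X_t\setminus B)$. By the decomposition theorem, this quotient embeds in the intersection cohomology $IH^n(Y_t)$. The latter local system is the generic part of the Radon transform of the simple perverse sheaf $IC_Y$. The Radon transform is an equivalence on perverse sheaves modulo constant ones (\cite{Bry}, \cite[Chapter IV]{KW}), and the claim follows.

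Suppose that $\lambda$ is not invariant. Then its orbit spans a space of $(k,k)$-classes containing the non-constant factor. The invariant part is a constant Hodge structure, so the step $F^{k+1}H^n(X_t)$ of the Hodge filtration is flat. Griffiths' description of the derivative of the period map gives $WS_{\sigma-e}\subseteq J$. By Macaulay duality $W\subseteq J$, which is impossible since $e<d-1$.

So $\lambda$ is invariant. By \cite[4.1.1]{Del} it extends to a smooth projective model of the universal hypersurface of $\P(\mathcal L)$. We can choose the model to contain the part lying over $\P^{n+1}\setminus B$, which is a projective bundle. The lowest weight cohomology of this bundle is generated by the two hyperplane classes. Hence $\lambda|_{X\setminus B}$ is a multiple of $\theta^k$, which is the assertion.
\end{proof}

We now describe the components in Theorem \ref{main}. Let $\Gamma$ be the palindromic polynomial of degree $2m$ whose $j$-th coefficient is $3j+1$ for $0\le j\le m$.

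\begin{prop}\label{models}
Let $F\in T$ be as in \eqref{m1}, \eqref{m2} or \eqref{m3}, and let $Z\subseteq X$ be the corresponding complete intersection or scroll, assumed of dimension $k$. Then $[Z]$ is non-trivial, and its function $h$ is respectively
\[
[e][d-e][m+1]^{s-1},\qquad [2]^2[m]^2[m+1]^{s-2},\qquad\Gamma\,[m+1]^{s-2}.
\]
The local Hodge locus of $[Z]$ is smooth and consists of forms of the same shape. The varieties $\Sigma_e$, $\Sigma_{2,2}$ and $\Ssc$ are components of $\HL_{n,d}$, of codimension $h(d)$.
\end{prop}

\begin{proof}
The first two cases are Dan's theorem \cite{Dan}; see \cite[Example 2.1]{Vil}. We adapt that argument to the third.

The data in \eqref{m3} form an irreducible family, so non-triviality can be checked at one point. Take a smooth surface $\{G_0(y)=0\}$ of degree $d$ containing a twisted cubic and a line disjoint from it. In coordinates $(y,z,\ell)$ put
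\begin{equation}\label{cone}
F_0=G_0(y)+\sum_{i=1}^{k-1}\ell_i(z_i^{d-1}+\ell_i^{d-1}).
\end{equation}
Here $Z$ is the cone over the twisted cubic in $\{\ell=0\}$. Join the line to one zero of $z_i^{d-1}+\ell_i^{d-1}$ on each $(z_i,\ell_i)$-line. This gives a $\P^k\subseteq\{F_0=0\}$ disjoint from $Z$, so $[Z]$ is not a multiple of $\theta^k$.

Let $\fa$ be generated by the $\ell_i$, the $Q_i$ and the $2\times2$ minors in \eqref{m3}. It contains $J$, so $S/\fa$ is Artinian and the minors generate an ideal of height four. By \cite{GN} this ideal is Gorenstein, and its resolution ends in $S(-2d)$. Its $h$-polynomial is therefore palindromic of degree $2m$, and by the same resolution it agrees with $(1-3t^2+2t^3)/(1-t)^4$ up to degree $m$. So $S/\fa$ is Gorenstein of socle degree $\sigma$, with Hilbert series $\Gamma[m+1]^{s-2}$.

The differential of the parametrization \eqref{m3} has image $\fa_d$, so $\fa_d\subseteq I_d$. Since $\fa$ is generated in degrees at most $d\le\sigma$, we get $\fa\subseteq I$. Equality holds because the socle degrees agree. Thus the parametrization fills the local Hodge locus, which is smooth. Any non-trivial class which is Hodge along this locus has ideal $\fa$ for the same reason, so its primitive part is proportional to $[Z]_\prim$. Hence $\Ssc$ is a component.
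\end{proof}

Let $\tau=\Gamma[m+1]^{s-2}$ if $d\ne4$, and $\tau=[2]^4[3]^{s-2}$ if $d=4$. Then $\codim\Sigma_*=\tau_d$. Put
\[
a=[m+1]^s,\qquad b=[m+1]^{s-1},\qquad c=[m+1]^{s-2},\qquad\alpha_j=\tbinom{k+j}{k}.
\]
We have $a_j=\alpha_j-s\alpha_{j-m-1}$ for $j\le2m+1$. For $j\le d$,
\begin{equation}\label{tau}
\tau_j=\begin{cases}
a_j+2a_{j-1}-4b_{j-m-1}&\text{if }d\ge5,\\
2a_j-c_j-c_{j-4}&\text{if }d=4,\\
a_j+2c_{j-1}&\text{if }d=3,
\end{cases}
\end{equation}
as one sees by checking $s=2$ and multiplying by $[m+1]^{s-2}$. This gives the value of $\kappa_*$.

\section{Estimates from monomials}\label{monomials}

The following statement combines the Eisenbud--Green--Harris conjecture, proved in \cite[Introduction, Artinian case]{OAI}, with the theorem of Clements and Lindstr\"om \cite{CL}.

\begin{thm}\label{egh}
Let $\mathfrak b\subseteq S$ be a homogeneous ideal containing a regular sequence of degrees $m_1+1\ge\dots\ge m_{2s}+1\ge2$. Order the divisors of $\prod x_i^{m_i}$ of each degree by declaring $x^u<x^v$ if $u_i<v_i$ at the last index where they differ. Select the first $\dim(S/\mathfrak b)_j$ of them in each degree $j$. Then every divisor of a selected monomial is selected.
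\end{thm}

\begin{prop}\label{lex}
Let $\psi\ne0$ be a functional killed by $J$, of degree $qm+\varepsilon$ with $0\le\varepsilon<m$.
\begin{enumerate}
\item[(a)] We have $h_\psi\ge[\varepsilon+1][m+1]^q$.
\item[(b)] Assume $\varepsilon\le1$ and $q<2s$. Let $e\ge1$ and $1\le i\le m$. Let $\fl$ be a lexicographic ideal of $A=\C[y_1,\dots,y_q]/(y_1^{m+1},\dots,y_q^{m+1})$ generated in degrees at most $e-\varepsilon+i$, and put
\[
\chi(j)=\sum_{l=0}^{i-1}\dim A_{j-\varepsilon+l}+\dim\fl_{j-\varepsilon+i}.
\]
If $h_\psi(e)\ge\chi(e)$, then $h_\psi(j)\ge\chi(j)$ for all $j\ge e$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Theorem \ref{egh} to $\Ann\psi$. Put $D=qm+\varepsilon$ and $\omega=(x_1\cdots x_q)^m$. The first monomial of degree $D$ is $\omega x_{q+1}^\varepsilon$, which gives (a).

For (b), set $y_l=x_{q+1-l}$. The list of monomials of degree $D-j$ begins with the $x_{q+1}^l\,\omega/u$, where $u$ is a monomial of $A_{j-\varepsilon+l}$. They are ordered by increasing $l$, and then by decreasing lexicographic order of $u$. So the first $\chi(j)$ of them are those with $l<i$, together with those with $l=i$ and $u\in\fl$. These are selected for $j=e$, because $h_\psi(D-e)=h_\psi(e)$. For $j\ge e$ each of them divides one from the case $j=e$. Thus $h_\psi(j)=h_\psi(D-j)\ge\chi(j)$.
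\end{proof}

\section{Reduction of Theorem \ref{main} to a weighted inequality}\label{reduction}

Let $p\ge0$, and let $w_i$ be the number of monomials of degree $i$ in $p$ variables. Thus $w_0=1$ and $p=w_1\le w_2\le\cdots$. For a Hodge family put
\[
\delta_j=H(j)-\tau_j,\qquad\Delta_p=\sum_{j=1}^dw_{d-j}\,\delta_j-p(s-2).
\]
In particular $\Delta_0=\codim V-\kappa_*$.

\begin{thm}\label{weighted}
Let $(V,\lambda)$ be a Hodge family with $\sigma\ge d$ and $V\cap\Spl=\emptyset$. Assume that $d\ge7$ or $s+p\ge6$, and that $\Delta_p\le0$. Then, after shrinking $V$, one of the following holds.
\begin{enumerate}
\item[(i)] At every point, $I_1\ne0$ and $\lambda$ is supported on $Z(I_1)$.
\item[(ii)] We have $s=2$, and at a very general point $\lambda_\prim$ is proportional to $[C]_\prim$, where $C$ is a twisted cubic if $d\ge5$ and an intersection of two quadrics if $d=4$.
\item[(iii)] We have $d=3$, $s\ge6$ and $p\ge4$.
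\end{enumerate}
\end{thm}

We will apply this to linear sections, using the three propositions below. We also use the Lefschetz theorem for complements \cite{HLe}: if $U$ is the complement of a projective hypersurface and $L$ is a general linear subspace, then $H^i(U)\to H^i(U\cap L)$ is bijective for $i<\dim L$ and injective for $i=\dim L$.

In the first two propositions, $E$ is a vector space of dimension $2r+p$, with $r\ge2$. Given a subspace $E'$ of dimension $2r$, we choose coordinates $y=(y_1,\dots,y_{2r})$ and $z=(z_1,\dots,z_p)$ with $E'=\{z=0\}$. The nearby subspaces are $\{z=Ay\}$.

\begin{prop}\label{restr}
Let $K$ be a space of forms of degree $d$ on $E$, and let $K'$ be its restriction to a general $E'$. Put $K'_j=\{u\in\C[y]_j:u\,\C[y]_{d-j}\subseteq K'\}$. Then
\[
\codim K\ge\sum_{j=0}^dw_{d-j}\codim K_j'.
\]
\end{prop}

\begin{proof}
Let $K^{(i)}\subseteq\C[y]_{d-i}\otimes\C[z]_i$ consist of the parts of degree $i$ in $z$ of the elements of $K\cap(z)^i$. Then $K^{(0)}=K'$ and $\dim K=\sum\dim K^{(i)}$. Since $E'$ is general, $K\cap(z-Ay)^i$ has constant dimension for small $A$. So $P\in K\cap(z)^i$ extends to a family $P_t\in K\cap(z-tAy)^i$. Differentiating at $t=0$ shows that each operator $y_a\,\partial/\partial z_b$ maps $K^{(i)}$ to $K^{(i-1)}$. Applying $i$ such operators gives $K^{(i)}\subseteq K'_{d-i}\otimes\C[z]_i$.
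\end{proof}

\begin{prop}\label{lift}
Let $G$ be a form of degree $d$ on $E$, with $rm\ge d$. Suppose that, for $E'$ in an open set of the Grassmannian, $G|_{E'}$ defines a smooth hypersurface, and that these hypersurfaces carry a flat non-trivial Hodge cycle, with ideal $I(E')$. After shrinking the open set, there is a subspace $M\subseteq E$ of codimension $\dim I(E')_1$ such that $M\cap E'$ is the zero space of $I(E')_1$ for all $E'$.
\end{prop}

\begin{proof}
We may assume that $L=I(E')_1$ has constant positive dimension. Put $R=\C[y]/I(E')$. Fix a local section $\ell$ of $L$ and a vector $v\in\C^p$. For a linear form $u(y)$, move $E'$ in the direction $\dot Ay=u(y)v$. The derivative of $G(y,Ay)$ is $uU$, where $U=\partial_vG(y,0)$. Let $\rho(u)\in R_1$ be the derivative of $\ell$. Differentiating $\ell\phi_0=0$ gives $\rho(u)\phi_0=u\,\ell U\phi_1$. Therefore
\[
u'\rho(u)=u\,\rho(u')\quad\text{in }R_2 .
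\]
It follows that $\rho$ vanishes on $L$, so it is an endomorphism of $R_1$.

We claim that $\rho$ is scalar. Otherwise subtract an eigenvalue. The kernel and the image are then non-zero, their product in $R_2$ is zero, and their dimensions add up to $\dim R_1<2r$. One of them, say $W$, has dimension $w\le r-1$. The $w$-dimensional space $W\phi_0$ consists of functionals of degree $rm-1$. They are killed by the Jacobian ideal and by a space of linear forms of codimension $w$. So they factor through a complete intersection of $w$ forms of degree $m+1$ in $w$ variables, whose socle has degree $wm$ and dimension one. This forces $m=1$ and $w=r-1=1$, contradicting $rm\ge d$.

Thus there is a bilinear form $\beta$ on $L\times\C^p$ such that $\dot\ell(y)=\beta(\ell,\dot Ay)$ for $y$ in the zero space $L^\perp$. Consider the manifold of pairs $(E',x)$ with $0\ne x\in L^\perp$, and its projection to $E$. The image of the differential at $(E',x)$ is
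\[
M(E')=\{(\dot y,\dot z):\ \ell(\dot y)+\beta(\ell,\dot z)=0\text{ for all }\ell\in L\}.
\]
This space is independent of $x$, has codimension $\dim L$, and meets $E'$ in $L^\perp$. By the constant rank theorem, $M(E')$ is locally constant along the fibres of the projection. The fibre over $x$ has dimension $(2r-1)p$, so it is open in the set of all $E'$ containing $x$. Hence the derivative of $E'\mapsto M(E')$ vanishes on every $\dot A$ which kills a non-zero vector of $L^\perp$. These $\dot A$ span the tangent space, because $\dim L^\perp\ge r\ge2$. So $M(E')$ is constant.
\end{proof}

For a linear space $\Lambda\cong\P^{k+r}$ in $\P^{n+1}$, with $r\ge1$, duality gives
\begin{equation}\label{dual}
H^{2r-1}(\Lambda\setminus X)\cong\ker\big(H_n(X\cap\Lambda)\to H_n(\Lambda)\big).
\end{equation}
Thus a Hodge cycle is supported on $\Lambda$ exactly when its primitive part comes from a Hodge class $\gamma\in H^{2r-1}(\Lambda\setminus X,\Q)$.

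\begin{prop}\label{conelemma}
Let $\Lambda\cong\P^{k+2}$, and let $\Lambda'\subseteq\Lambda$ be a $\P^3$ with $X'=X\cap\Lambda'$ smooth. Suppose that a Hodge class $\gamma\in H^3(\Lambda\setminus X)$ restricts to a non-zero multiple of $[C]_\prim$ in $H^3(\Lambda'\setminus X)\cong H^2(X')_\prim$. If $C$ is a line, an intersection of two quadrics (with $d\ge4$), or a twisted cubic, then $F$ lies in $\Sigma_1$, $\Sigma_{2,2}$ or $\Ssc$, respectively.
\end{prop}

\begin{proof}
Choose coordinates $(y,z,\ell)$ with $\Lambda=\{\ell=0\}$ and $\Lambda'=\{\ell=z=0\}$, and let $G=F|_\Lambda$. The parameters $(t,Q_1,\dots,Q_{k-1})$ for which $G(y,tz)+\sum\ell_iQ_i$ lies in $T$ form a Zariski open subset of an affine space. This family contains $F$, and it contains the form $F_0$ of \eqref{cone} with $G_0=G(y,0)$.

Pull $\gamma$ back by $(y,z)\mapsto(y,tz)$ and apply the Gysin map of $\Lambda\subseteq\P^{n+1}$. Both operations are defined on the total spaces of the complements, so they give a flat family of primitive Hodge cycles. At $F_0$ we obtain a non-zero multiple of the primitive class of the cone over $C$. By Proposition \ref{models}, the members near $F_0$ lie in the stated component. By irreducibility all members do.
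\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion was proved in \S\ref{periods}. Let $\Sigma$ be a component different from the $\Sigma_e$, of codimension $N\le\kappa_*$. We must show that $\Sigma=\Sigma_*$.

Let $r\ge1$ be minimal such that a very general member of $\Sigma$ has a non-trivial Hodge cycle supported on some $\P^{k+r}$. Since $\Sigma\not\subseteq\Spl$, we have $2\le r\le s$. Put $p=s-r$, and fix $\Lambda=\P(E)\cong\P^{k+r}$. The members of $\Sigma$ with such a cycle supported on $\Lambda$ form a countable union of locally closed subvarieties, by \cite{CDK}. The Grassmannian of these linear spaces has dimension $p(s+r)$. So one of the subvarieties has codimension at most $N+p(s+r)$ in $T$, and its translates are dense in $\Sigma$. Choose a small smooth open subset $V_0$ of it, disjoint from $\Spl$, over which the pairs $(X,X\cap\Lambda)$ are topologically trivial. By Baire's theorem we may assume that the cycle comes from a flat Hodge class $\gamma\in H^{2r-1}(\Lambda\setminus X)$.

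Write $F=G+\sum_{i=1}^p\ell_iQ_i$, where $G=F|_E$ and the $\ell_i$ define $\Lambda$. The singular locus of $G$ misses $Z(Q_1,\dots,Q_p)$, so it has dimension less than $p$. Hence the section $X'$ by a general $\Lambda'=\P(E')\cong\P^{2r-1}$ is smooth. By the Lefschetz theorem, $\gamma$ restricts to a non-zero primitive Hodge cycle $\lambda'$ on $X'$.

\medskip\noindent\textbf{The case $(r,d)=(2,3)$.} The section by a general $\P^4\subseteq\Lambda$ is a cubic threefold with isolated singularities, and $H^3(\P^4\setminus X)\cong H^3(\Lambda\setminus X)\ne0$. So its fourth Betti number exceeds one. Marquand and Viktorova \cite[Theorem 1.5 and \S3.1]{MV} prove that such a threefold contains a plane or a cubic scroll. Replace $\gamma$ by the class in $H^3(\Lambda\setminus X)$ corresponding to this surface. Proposition \ref{conelemma} gives $F\in\Sigma_1\cup\Ssc$. Hence $\Sigma=\Ssc$.

\medskip\noindent\textbf{The other cases.} Now $rm\ge d$. We first check that a general $X'$ does not lie in the locus $\Spl$ of its own dimension. Otherwise we could choose a cycle of type \eqref{m1} in $X'$, varying holomorphically with $E'$. By Propositions \ref{models} and \ref{lift}, its span would be $\P(M\cap E')$ for a fixed $M$. If the cycle is linear, $\P(M)$ is a $\P^k$ contained in $X$. If not, $\P(M)$ is a $\P^{k+1}$, and $F|_M$ factors by Bertini's theorem. Both contradict $F\notin\Spl$.

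Let $\iota\colon\C^{2r}\to E$ range over linear embeddings. Restrict $(F,\iota)$ to a small open set on which $F\mapsto G$ and $(F,\iota)\mapsto G\circ\iota$ have constant rank. The forms $G\circ\iota$ and the classes $\lambda'$ give a Hodge family $(V',\lambda')$ in $2r$ variables, disjoint from $\Spl$. Let $H$, $\tau$ and $\Delta_p$ refer to this family. The tangent space $K$ to the family of the forms $G$ has codimension at most $N+p(s+r)$, and $\iota^*K$ is tangent to $V'$. Proposition \ref{restr} gives
\[
N\ge\sum_{j=0}^dw_{d-j}H(j)-p(s+r).
\]
On the other hand, $\kappa_*$ is the coefficient of $t^d$ in $\tau\cdot(1-t^{d-1})^p/(1-t)^p$, and $\tau_1=r+2$. So
\[
\kappa_*=\sum_{j=0}^dw_{d-j}\tau_j-p(s+2).
\]
Therefore $\Delta_p\le N-\kappa_*\le0$. Theorem \ref{weighted} applies to $V'$, with $r$ in place of $s$.

In case (i), Proposition \ref{lift} gives a hyperplane $\Pi\subseteq\Lambda$ such that $\lambda'$ is supported on $\Pi\cap\Lambda'$ for an open set of $\Lambda'$. By \eqref{dual}, $\gamma$ vanishes on $\Lambda'\setminus(X\cup\Pi)$. By the Lefschetz theorem it vanishes on $\Lambda\setminus(X\cup\Pi)$, so it comes from $H^{2r-3}(\Pi\setminus X)$. Our cycle is then supported on $\Pi$, contradicting the minimality of $r$.

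In case (iii) we have $d=3$, $r\ge6$ and $s\ge10$. Apply Theorem \ref{weighted} again, now with $p=0$, to a Hodge family which is open in $\Sigma$. Only (i) is possible, so the minimality of $r$ gives $h(1)\ge s+r\ge s+3$. Proposition \ref{lex}(b), with $e=i=1$ and $\fl=y_1(y_2,y_3,y_4)$, gives the contradiction
\[
N\ge\tbinom s3+\tbinom{s-2}2+\tbinom{s-3}2+\tbinom{s-4}2>\tbinom s3+2\tbinom{s-2}2=\kappa_*.
\]

So (ii) holds. By Proposition \ref{conelemma}, a very general $F\in V_0$ lies in $\Sigma_*$. Hence $\Sigma=\Sigma_*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{order}]
Let $\kappa_e=\codim\Sigma_e$. For $2e+2\le d$, Proposition \ref{models} shows that $\kappa_{e+1}-\kappa_e$ is the coefficient of $t^{d-e}$ in $[d-2e-1][m+1]^k$. It is positive because $km\ge e+2$. For $e\le3$, the palindromic polynomial $[e][d-e][m+1]$ is strictly smaller than $\Gamma$ in degrees $1,\dots,2m-1$; for $d=4$ the same holds with $[2]^4$ in place of $\Gamma$. This gives $\kappa_e<\kappa_*$. Finally, if $k\ge d-2\ge4$, then for every $e$
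\[
\kappa_e\le\tbinom{k+1+d}{d}-\tbinom{k+4}{3}<\tbinom{k+d}{d}+\tbinom{k+d}{d-1}-(k^2+8k+3)\le\kappa_*,
\]
because $\binom{k+d}{d-1}=\frac{k+d}{k+1}\binom{k+d-1}{d-1}$. Now apply Theorem \ref{main}.
\end{proof}

\section{Proof of Theorem \ref{weighted}}\label{proof}

In this section and the next we keep the hypotheses of Theorem \ref{weighted}, and we assume that (iii) fails. All inequalities involving $H$ are meant in degrees at most $d$.

\begin{prop}\label{step1}
We have $M_{\sigma+m}=0$.
\end{prop}

\begin{proof}
Suppose that $\mu$ is a non-vanishing section of $M_{\sigma+m}$. We claim that
\begin{equation}\label{big}
H\ge[m+1]^{s+1}+t[m][m+1]^{s-1}.
\end{equation}
By Proposition \ref{lex}(a), $h_\mu\ge[m+1]^{s+1}$. If $h_\mu(1)\ge s+2$, apply Proposition \ref{lex}(b) with $e=i=1$, taking $\fl=(y_1^2)$ for $m\ge2$ and $\fl=(y_1y_2)$ for $m=1$. This adds $t[m-1][m+1]^s$, respectively $t[2]^{s-1}$, to the bound, and \eqref{big} follows.

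So let $h_\mu(1)=s+1$, and put $W=(\Ann\mu)_1$. Then $Z(W)\cong\P^{k+1}$. Since $F\notin\Spl$, Proposition \ref{supp} shows that $W$ is obstructed at some order $i$. Choose a section $\ell$ of $W$ with $\nu=\ell^{i+1}\phi_i\neq0$. If $i=0$, then \eqref{big} follows from \eqref{add} and Proposition \ref{lex}(a).

If $i\ge1$, then $\nu$ is killed by $J$ and has degree at least $\sigma+m$. Put $E_j=(K_j:\ell)\,\nu$. Then $S_1E_j\subseteq E_{j+1}$ for $j<d$, and the first inequality of \eqref{add} gives
\[
H(j)\ge h_\mu(j)+h_\nu(j-1)-\dim E_j .
\]
We bound the spaces $E_j$.
\begin{itemize}
\item By Proposition \ref{obs}, $E_d\subseteq S_1\ell^{i-1}\phi_{i-1}$. As $W$ kills $\ell^{i-1}\phi_{i-1}$, we get $\dim E_d\le s+1$.
\item A non-zero $\psi\in E_{d-2}$ would have degree at least $\sigma+1$, so $\dim S_2\psi\ge a_2+a_1>s+1$. Hence $E_j=0$ for $j\le d-2$.
\item The elements of $E_{d-1}$ have some degree $D\ge\sigma$. Two distinct monomials of degree $D$ with exponents at most $m$ have together at least $2s-1$ divisors of degree $D-1$, and at least $2s$ if $m\ge2$. This exceeds $s+1$. So Theorem \ref{egh}, applied to $\Ann E_{d-1}$, gives $\dim E_{d-1}\le1$.
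\end{itemize}
Up to degree $m+1$ we have $[m+1]^{s+1}-t^m-(s+1)t^{m+1}\ge[m][m+1]^{s-1}$. This proves \eqref{big}.

Consequently $\delta\ge\Theta\,[m+1]^{s-2}$, where $\Theta=[m+1]^3+t[m][m+1]-\Gamma$. If $m\ge2$, expanding gives $\Theta_j\ge\binom j2$ for $j\le d$. Then all $\delta_j\ge0$, with $\delta_{d-1}\ge s-2$ and $\delta_d>0$, so $\Delta_p>0$. If $m=1$, then $\Theta=3t^2+t^3$ and $\Delta_p\ge1+3p+(3-p)(s-2)$. This is positive for $s\le5$ and for $p\le3$. In each case we have a contradiction.
\end{proof}

By Propositions \ref{obs} and \ref{supp}, every non-trivial Hodge cycle at $F$ is now supported on the zero set of the linear forms in its ideal. Since $F\notin\Spl$,
\begin{equation}\label{span}
\text{every non-trivial Hodge cycle at $F$ has }h(1)\ge s+2 .
\end{equation}
If $I_1\ne0$ we are in case (i). \emph{From now on we assume $I_1=0$.} Then $\delta_1=s-2$, so $\Delta_p\ge\sum_{j\ge2}w_{d-j}\delta_j$. In particular the following is impossible:
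\begin{equation}\label{win}
\delta_j\ge0\ \text{ for }2\le j<d,\qquad\delta_d>0 .
\end{equation}
We must reach a contradiction if $s\ge3$, and prove (ii) if $s=2$. In the rest of this section $d\ge5$.

Suppose that a linear form $\ell\ne0$ kills some $\psi\in M_D$ with $D\ge d$. Since $\ell\phi_0\ne0$, \eqref{add} and Proposition \ref{lex}(a) give
\begin{equation}\label{add2}
H(j)\ge h_\psi(j)+a_{j-1}-b_{j-m-1}.
\end{equation}
For $0\ne\psi\in M_{\sigma+1}$ we have $h_\psi(j)\ge a_j+a_{j-1}$, so this would give $\delta_j\ge3b_{j-m-1}$, and hence \eqref{win}. Therefore
\begin{equation}\label{full}
h_\mu(1)=2s\quad\text{for all non-zero }\mu\in M_{\sigma+1}.
\end{equation}

\begin{prop}
If $s=2$ and $d\ge5$, then (ii) holds.
\end{prop}

\begin{proof}
By hypothesis $p\ge1$ or $d\ge6$. We first show that $\lambda$ is supported on the base locus of a pencil of quadrics.

Suppose $M_{\sigma+1}\ne0$. For any non-zero $\mu$ in this space, use \eqref{full} and Proposition \ref{lex}(b) with $e=1$, $i=2$ and $\fl=(y_1^2)$. The difference $h_\mu(j)-\tau_j$ is non-negative for $j<m$, and is at least $-1,2,2$ for $j=m,m+1,m+2$. Since $\Delta_p\le0$, we must have $\delta_2=0$, that is, $\dim K_2=3$. If $K_2$ were obstructed, necessarily at an order $i\ge1$, we would get a section $g$ with $\nu=g^{i+1}\phi_i\ne0$. By Proposition \ref{obs},
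\[
S_m\nu\subseteq K_d\,g^i\phi_i\subseteq S_2\,g^{i-1}\phi_{i-1},
\]
so $h_\nu(m)\le H(2)=7$. But $\nu$ has a non-zero multiple $\mu\in M_{\sigma+1}$, and $h_\mu(m)\ge3m\ge9$. So $K_2$ is unobstructed, and $\lambda$ is supported on $Z(K_2)$.

Suppose $M_{\sigma+1}=0$. Then $I_2$ is unobstructed, and it is enough to show $\dim I_2\ge2$. Otherwise $h(2)\ge9$. Proposition \ref{lex}(b), with $e=i=2$ and $\fl=(y_1^3)$, gives $h(j)\ge3j+3$ for $2\le j\le m-2$, and $h(m-1),h(m)\ge3m-1$. Using the symmetry of $h$, we get $\delta_2\ge2$, $\delta_m\ge-2$, $\delta_{m+1}\ge1$, and $\delta_j\ge0$ for all other $j$, with $\delta_d\ge2$ if $d\ge6$. So $\Delta_p>0$, a contradiction.

Since $F\notin\Spl$, every irreducible plane curve on $X$ is a full plane section. So the base locus of the pencil contains a non-degenerate irreducible curve $C\subseteq X$. Either $C$ is the whole base locus, or $C$ is a twisted cubic and the residual line is not on $X$. In both cases $\lambda_\prim$ is proportional to $[C]_\prim$. In the first case $h=[2]^2[m]^2$, so $\delta\ge0$, $\delta_2\ge1$ and $\delta_d\ge d-5$, giving $\Delta_p>0$. Hence $C$ is a twisted cubic.
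\end{proof}

\begin{prop}\label{variety}
Let $s\ge3$, $d\ge5$ and $e=\lfloor(d-1)/2\rfloor$. Then $Z(I_e)$ has a non-degenerate irreducible component $Y$, of dimension at least $k$, which supports a non-trivial Hodge cycle.
\end{prop}

\begin{proof}
We first show that one cannot have
\begin{equation}\label{two}
H(j)\ge2a_j-c_j-b_{j-m}+a_{j-1}-b_{j-m-1}\qquad(1\le j\le d).
\end{equation}
Indeed, $a_j-a_{j-1}=b_j-b_{j-m-1}$ and $b_j=c_j+\dots+c_{j-m}$. So \eqref{two} and \eqref{tau} give
\[
\delta_j\ge(c_{j-1}+\dots+c_{j-m})-b_{j-m}+2b_{j-m-1}\ge c_{j-m}-b_{j-m}+2b_{j-m-1}=b_{j-m-1},
\]
which implies \eqref{win}.

Take $\fl=y_1(y_1,y_2)$, so that $\dim\fl_{j+1}=a_j-c_j-b_{j-m}$. A non-zero $\mu\in M_{\sigma+1}$ has $h_\mu(1)\ge s+3$ by \eqref{full}. Proposition \ref{lex}(b), starting in degree $1$ with $i=2$, would then give \eqref{two}. So $M_{\sigma+1}=0$, and $\lambda$ is supported on $Z(I_e)$.

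Let $Y$ be a component of $Z(I_e)$ supporting a non-trivial Hodge cycle, with functional $\psi\in M_\sigma$. By \eqref{span} and Proposition \ref{lex}(b), with $i=1$ and the same $\fl$, we have $h_\psi(j)\ge2a_j-c_j-b_{j-m}$. If $Y$ lay in a hyperplane, a linear form would kill $\psi$, and \eqref{add2} would give \eqref{two}.
\end{proof}

If $\dim Y=k$, a general section by $k$ hyperplanes consists of $\deg Y$ points spanning a $\P^s$. The first difference of a Hilbert function dominates the Hilbert function of a general hyperplane section. So the Hilbert series of $Y$ is at least $(1+st)/(1-t)^s$, and at least $(1+st+t^2)/(1-t)^s$ if $\deg Y>s+1$. If $\dim Y>k$, the second bound holds, as one sees by cutting with general hypersurfaces of large degree. Therefore
\begin{equation}\label{cast}
h(j)\ge\alpha_j+s\alpha_{j-1}\qquad(j\le e),
\end{equation}
and we may add $\alpha_{j-2}$ to the right side unless $\dim Y=k$ and $\deg Y=s+1$.

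In particular $h(2)\ge a_2+s^2=a_2+a_3-c_3$. Proposition \ref{lex}(b), starting in degree $2$ with $i=1$ and $\fl=(y_1,y_2)$, gives
\begin{equation}\label{quad}
\delta_j\ge a_{j+1}-c_{j+1}-2a_{j-1}+4b_{j-m-1}\qquad(2\le j\le d).
\end{equation}
We now obtain a contradiction for $s\ge3$ in two ranges. Together they cover all $d\ge5$, except for $d\le6$ with $s\le5$.

\medskip\noindent\textbf{Case 1: $k\ge d$, or $k\ge5$ and $d\le8$.} Since $c_{j+1}\le\alpha_{j+1}-2\alpha_j+\alpha_{j-1}$, inequality \eqref{quad} implies
\[
\delta_j\ge\frac{2k-j}{j}\,\alpha_{j-1}-s\alpha_{j-m}+4b_{j-m-1}.
\]
The ratios $(2k-j)/j$ and $\alpha_{j-1}/\alpha_{j-m}$ (for $j\ge m$) decrease with $j$. So \eqref{win} follows once
\[
(2k-d)\,\alpha_{d-1}\ge d\,s\,\alpha_2 .
\]
For $k\ge d\ge5$ this holds because $\alpha_{d-1}\ge\alpha_4\ge s\alpha_2$. For $k=5$ and $d=6,7,8$ it reads $1008\ge756$, $1386\ge882$ and $1584\ge1008$. It persists for larger $k$, since $\alpha_{d-1}/(s\alpha_2)$ increases with $k$.

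\medskip\noindent\textbf{Case 2: $d\ge9$ and $2\le k<d$, or $d\in\{7,8\}$ and $2\le k\le4$.} We claim that $\alpha_{e+1}+\alpha_{e-2}\le s\alpha_{e-1}$, that is,
\[
\frac{(k+e)(k+e+1)}{e(e+1)}+\frac{e-1}{k+e-1}\le k+1 .
\]
The left side is convex in $k$, so we check the endpoints. At $k=2$ it is $2+\frac{2e+6}{e(e+1)}\le3$. For $e=3$ and $k=4$ it is $5$. For $e\ge4$ and $k=2e+1\ge d-1$ it is less than $10$. This proves the claim.

By \eqref{cast}, $\delta_j\ge0$ for $j\le e$, and Proposition \ref{lex}(b) applies with $i=2$ and $\fl=(y_1^4)$. As $\dim\fl_{j+2}=\alpha_{j-2}-\alpha_{j+1-m}$, we obtain for $e\le j\le d$
\begin{equation}\label{third}
\delta_j\ge\tbinom{k+j}{k-1}+\tbinom{k+j-2}{k-2}-f_j,\qquad f_j=\alpha_{j+1-m}+s\alpha_{j-m}-2s\alpha_{j-m-2}-4b_{j-m-1}.
\end{equation}
The term $f_j$ vanishes unless $j=d-3,d-2,d-1,d$, and these indices are at least $4,5,6,7$.

For $s=4$ the four values of $f_j$ are $1,8,22,40$, while $\binom{k+j}{k-1}$ is at least $21,28,36,45$. For $s\ge5$ the values of $f_j$ are at most $1,2s,2s^2,s^3$. The binomials are at least $56,84,120,165$ when $s=5$, and increasing $s$ by one multiplies them by $\frac{s+j}{s-1}\ge(1+\frac1s)^3$. So \eqref{win} holds for $s\ge4$.

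For $s=3$ the last four bounds in \eqref{third} are $d-1$, $d-5$, $d-9$ and $d-11$. Their partial sums are positive, so $\Delta_p>0$ if $p\ge1$. Let $p=0$. If $Y$ is not a quartic surface, then $h(3)\ge31$. We can then start in degree $3$ with $\fl=(y_1^3)$, which adds $b_{d-1}=d-2$ to the last bound. So $\delta_d\ge2d-13>0$. If $Y$ is a quartic surface, it lies on $X$, since it supports a non-trivial cycle. Surfaces of minimal degree in $\P^5$ form finitely many orbits under $\mathrm{PGL}_6$, which has dimension $35$. Therefore
\[
\codim V\ge\alpha_d+3\alpha_{d-1}-35>\alpha_d+2\alpha_{d-1}-23=\tau_d .
\]
In all cases $\Delta_p>0$, a contradiction.

\section{The remaining cases in degrees 3 to 6}\label{small}

We continue to assume $I_1=0$ and $M_{\sigma+m}=0$.

\medskip\noindent\textbf{Case 3: $d=3$.} Here $s\ge3$. Since $h(1)=2s$, Proposition \ref{lex}(b), with $e=i=1$ and $\fl=(y_1,y_2y_3)$, gives
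\[
h(j)-\tau_j\ge\tbinom{s-1}{j}+\tbinom{s-3}{j-1}-2\tbinom{s-2}{j-1}.
\]
For $s\ge6$ this is positive at $j=2,3$. For $s=3,4,5$ we also use $h(j)=h(s-j)$, and find that $(\delta_2,\delta_3)$ is at least $(1,0)$, $(0,2)$ and $(2,2)$, respectively. So $\Delta_p>0$ whenever $s+p\ge4$.

\medskip\noindent\textbf{Case 4: $d=4$ and $s\ge6$.} For every $s\ge3$, Proposition \ref{lex}(b), with $e=i=1$ and $\fl=(y_1)$, gives
\begin{equation}\label{quartic}
\delta_j\ge h(j)-\tau_j\ge c_j+c_{j-4}-b_{j-2}.
\end{equation}
For $s\ge6$ we have $c_3\ge(s-2)(s-3)\ge b_1$ and $c_4\ge\binom{s-2}2+3\binom{s-2}3\ge\binom s2=b_2$. So \eqref{win} holds.

\medskip\noindent\textbf{Case 5: $4\le d\le6$ and $3\le s\le5$.} The table gives the lower bounds for $(\delta_1,\dots,\delta_d)$ from \eqref{quartic} and \eqref{quad}, with $s-2$ subtracted from the entry $\delta_{d-1}$. In the first row we have also used $h(4)=h(2)$. Thus $\Delta_p$ is at least the sum of the entries with weights $w_{d-j}$.
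\[
\begin{array}{cc|l|c}
d&s&\text{lower bounds}&\text{weighted sum for }p=6-s\\\hline
4&3&1,\ 0,\ -3,\ 0&1\\
4&4&2,\ 2,\ -3,\ -4&4\\
4&5&3,\ 5,\ 0,\ -3&5\\
5&3&1,\ 3,\ 0,\ -5,\ -6&24\\
5&4&2,\ 8,\ 8,\ 0,\ -7&59\\
5&5&3,\ 15,\ 23,\ 20,\ 11&72\\
6&3&1,\ 3,\ 2,\ -2,\ -8,\ -10&40\\
6&4&2,\ 8,\ 10,\ 8,\ -3,\ -14&96\\
6&5&3,\ 15,\ 25,\ 33,\ 27,\ 11&114
\end{array}
\]
In each row the positive entries precede the negative ones. Increasing $p$ by one multiplies $w_i$ by $(p+i)/p$, which increases with $i$. Hence $\Delta_p>0$ for all $p\ge6-s$.

\medskip\noindent\textbf{Case 6: $d=4$ and $s=2$.} Here $p\ge1$ and $\delta_1,\delta_3,\delta_4\ge0$. So $H(2)\le6$, that is, $\dim K_2\ge4$. The quadrics in $K_2$ have no common linear factor, because such a factor would lie in $I_1$. Thus $(K_2)+J$ contains a regular sequence of degrees $3,3,2,2$. The first four monomials of degree four in Theorem \ref{egh} are
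\[
x_1^2x_2^2,\qquad x_1^2x_2x_3,\qquad x_1x_2^2x_3,\qquad x_1^2x_2x_4,
\]
and they have seven quadratic divisors. Hence $\dim M_4\le3$.

By Proposition \ref{obs}, $g\mapsto g^2\phi_1$ is a homogeneous quadratic map $K_2\to M_4$. It has a non-trivial zero $g$, which we can choose holomorphically after shrinking $V$. An obstruction for $\C g$ would have order at least two and would give $M_6\ne0$. So $\lambda$ is supported on $Z(g)$.

As $F\notin\Spl$, the quadric $Z(g)$ is irreducible and all components of $X\cap Z(g)$ are non-degenerate. They have degree at least three, so there are exactly two. Thus $\lambda_\prim$ is proportional to $[C]_\prim$ for a component $C$ of degree three or four. A twisted cubic has $h(2)=7$, which is too large. It remains to exclude a smooth rational quartic.

Such a curve has normal bundle $N_C=\cO_{\P^1}(7)^2$ \cite{EV}, and $S_j\to H^0(\cO_{\P^1}(4j))$ is onto for $j\ge2$. Consider the sequence
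\[
0\to\cO_{\P^1}(-2)\to N_C\xrightarrow{\,dF\,}\cO_{\P^1}(16)\to0 .
\]
Deformations of the pair $(C,X)$ are unobstructed. So $I_4$ contains, and hence equals, the hyperplane of quartics whose restriction to $C$ lifts to $H^0(N_C)$. By Serre duality, the restriction of any $q\in I_2$ then lifts to $H^0(N_C\otimes\cO_{\P^1}(-8))=0$. So $h(2)=9$, which is again too large. Therefore $C$ is an intersection of two quadrics, and (ii) holds. This completes the proof of Theorem \ref{weighted}.\qed

\section{Final comments}\label{final}

There are fifteen pairs $(n,d)$ with $\sigma\ge d$ outside the range of Theorem \ref{main}. For $(2,4)$, $(2,5)$ and $(4,3)$ its conclusion is false: there are infinitely many components, and $\kappa_*$ is the largest possible codimension. For $(2,6)$, $(6,3)$, $(8,3)$ and $(8,5)$ the proof applies without change. For the last of these, the weighted sums in Case 5 with $p=5-s$ are $1$, $11$ and $11$. We do not know whether the theorem holds for
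\[
(4,4),\ (6,4),\ (8,4),\ (4,5),\ (6,5),\ (4,6),\ (6,6),\ (8,6).
\]
Only the estimates of Case 5 are insufficient for these pairs.

The first entry of the list is still determined for them. Let $\sigma>d$, and let $(V,\lambda)$ be a Hodge family of codimension at most $\codim\Sigma_1=a_d$. Proposition \ref{lex}(a) gives $M_{\sigma+m}=0$. Proposition \ref{lex}(b), with $\fl=(y_1^2)$, or $\fl=(y_1y_2)$ for cubics, gives $h(1)=s$. By Propositions \ref{obs} and \ref{supp}, $\lambda$ is supported on a $\P^k$, so $V\subseteq\Sigma_1$. This recovers the classification of components in \cite[Theorem 1.1]{Vil} for all the pairs considered there.

Our results concern actual codimensions. They do not characterize a cycle by its Zariski tangent space at a special point, and the fake linear cycles of \cite{DV} show that such a characterization can already fail for $\Sigma_1$.

\end{document}
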